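\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\surf}{\mathrm{surf}}
\newcommand{\Conv}{\mathsf{Conv}}
\newcommand{\RS}{\mathsf{RS}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal Tolerant Convexity Testing\\ via the Limits of Local Estimators}
\author{Claude}
\date{Autonomous unpublished manuscript}

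\begin{document}
\maketitle

\begin{abstract}
We show that estimating the Gaussian distance from a function
$f:\R^n\to\{0,1\}$ to the nearest convex set, up to additive error $\eps$,
takes $2^{\widetilde\Theta(\sqrt n/\eps)}$ queries whenever
$\eps\ge 1/\sqrt n$ is below an absolute constant. The lower bound holds for
adaptive algorithms, and the upper bound uses only random samples. For
constant $\eps$, the previous lower bound was $2^{\Omega(n^{1/4})}$ and applied
only to non-adaptive algorithms. We turn any tolerant convexity tester into a
local estimator (a term of Nadimpalli and Patel) for a statistic on the hypercube, and then show that this
statistic has none.
\end{abstract}

\section{Introduction}

A function $f:\R^n\to\{0,1\}$ is \emph{convex} if it is the indicator of a
convex set. Convex sets are a basic class in high-dimensional learning and
testing. As is usual, we measure distances under the standard Gaussian measure
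$\gamma$, and write
\[
\dist(f,K):=\Pr_{x\sim\gamma}[f(x)\ne\ind_K(x)],
\qquad
\dist(f,\Conv):=\inf_{K\text{ convex}}\dist(f,K).
\]

\paragraph{Convexity Testing.}
A convexity tester must distinguish convex functions from functions that are
far from convex. Learning a convex set to constant accuracy takes
$2^{\widetilde\Theta(\sqrt n)}$ samples~\cite{KOS08}, and so does testing from
random samples~\cite{CFSS17}. Queries are much harder to argue against. The
lower bounds of~\cite{CDNSW25} for testers that choose their own points are
only polynomial in $n$.

\paragraph{Tolerant Convexity Testing.}
An \emph{$(\eps_1,\eps_2)$-tolerant tester}~\cite{PRR06} must, with
probability $2/3$, accept if $\dist(f,\Conv)\le\eps_1$ and reject if
$\dist(f,\Conv)\ge\eps_2$. Up to logarithmic factors and a constant factor in
the accuracy, solving this problem for all thresholds with gap $\eps$ is the
same as estimating $\dist(f,\Conv)$ to within $\pm\eps$. The known bounds are
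far apart:
\begin{itemize}
\item Convex sets have Gaussian surface area $O(n^{1/4})$~\cite{Bal93}, and so
are approximated by low-degree polynomials. This gives a distance estimator
with $n^{O(\sqrt n/\eps^4)}$ samples~\cite{KOS08}. The degree bound of
Pesenti, Slot and Wiedmer~\cite{PSW26} improves the exponent to
$\widetilde O(\sqrt n/\eps^2)$.
\item Chen, De, Nadimpalli, Servedio and Waingarten~\cite{CDNSW25} proved that
\emph{non-adaptive} tolerant testers need $2^{\Omega(n^{1/4})}$ queries for a
constant gap. We know of no super-polynomial lower bound for adaptive testers
in this regime.
\end{itemize}
So it was open whether queries allow tolerant testing to beat learning. For
juntas they do, by a square root in the exponent~\cite{NP24}. Our main result
is that for convex sets they do not.

\begin{theorem}\label{thm:lower}
There is a constant $c_0>0$ such that for every $\eps\in(0,c_0]$ there are
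$0<\eps_1<\eps_2<1/2$ with $\eps_2-\eps_1=\eps$ and the following property.
For all $n\ge 1/c_0$, every $(\eps_1,\eps_2)$-tolerant convexity tester on
$\R^n$, adaptive or not, makes
$2^{\Omega(\min\{\sqrt n/\eps,\;n\})}$ queries.
\end{theorem}

The proof also shows that tolerantly testing intersections of $k$ halfspaces
with a small constant gap takes $k^{\Omega(1)}$ queries once $n\ge\log^2k$. For
that class, De, Mossel and Neeman~\cite{DMN21} give a tester with
quasi-polynomially many queries in $k$.

We match Theorem~\ref{thm:lower} in both parameters by improving the
dependence on $\eps$ in the upper bound.

\begin{theorem}\label{thm:upper}
For $1/\sqrt n\le\eps\le 1/4$, one can estimate $\dist(f,\Conv)$ to within
$\pm\eps$, with probability $2/3$, from
$n^{O(\sqrt n\log^2(1/\eps)/\eps)}$ labeled Gaussian samples.
\end{theorem}

The two theorems determine the query complexity up to a factor of
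$O(\log n\log^2(1/\eps))$ in the exponent. Theorem~\ref{thm:upper} bounds only
the number of samples, and we make no claim about running time.

\begin{table}[t]
\centering
\begin{tabular}{@{}llll@{}}
\toprule
 & Gap & Bound & Model\\
\midrule
\cite{KOS08} & $\eps$ & $\exp(\widetilde O(\sqrt n/\eps^4))$ & Samples\\
\cite{PSW26} & $\eps$ & $\exp(\widetilde O(\sqrt n/\eps^2))$ & Samples\\
Theorem~\ref{thm:upper} & $\eps$ & $\exp(\widetilde O(\sqrt n/\eps))$ & Samples\\
\midrule
\cite{CDNSW25} & constant & $\exp(\Omega(n^{1/4}))$ & Non-adaptive queries\\
Theorem~\ref{thm:lower} & $\eps$ & $\exp(\Omega(\sqrt n/\eps))$ & Adaptive queries\\
\bottomrule
\end{tabular}
\caption{Bounds for tolerant convexity testing, for $\eps\ge1/\sqrt n$.}
\end{table}

\subsection{Technical Overview}

We describe the case of constant $\eps$ for the lower bound.

\paragraph{From Testers to Local Estimators.}
Nadimpalli and Patel~\cite{NP24} analyze tolerant testing by asking whether a
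certain statistic of a function on $a$ hidden ``action'' bits can be estimated
from a small Hamming ball. For juntas the statistic is the absolute value of
the mean. They estimate it from balls of radius $\widetilde O(\sqrt a)$ using
flat polynomials, which gives their algorithm. Their lower bound, which builds
on~\cite{PRW22,CDLNS24}, uses two distributions that differ in the statistic
but agree on smaller balls.

A similar question can be asked about convexity. A convex set in $\R^n$ has room for
about $2^{\sqrt n}$ independent facets~\cite{Naz03}, which corresponds to
$a\approx\sqrt n$ bits. The estimator of~\cite{NP24} then suggests that any
construction whose two cases differ in a mean will stop at
$2^{\sqrt a}=2^{n^{1/4}}$, exactly the known bound. We give a statistic that
convex sets can express and that has no local estimator of radius $o(a)$. We
take the term ``local estimator'' from~\cite{NP24}. Their polynomials do
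not enter our proofs.

The statistic we use is the value of a constraint satisfaction problem. A
convex set that contains two points contains their midpoint. If we reward it
for containing each of two points and penalize it for containing the midpoint,
then it must solve an independent set problem. We place such rewards and
penalties on regions of constant total Gaussian measure, so that
$\dist(f,\Conv)$ is essentially an affine function of the value
(Theorem~\ref{thm:transfer}). Each query reveals at most one constraint, so a
tester becomes a local estimator.

\paragraph{A Statistic Without a Local Estimator.}
Random linear constraints on an expander are hard to estimate~\cite{BOT02}, but
we cannot use an expander. Two points and their midpoint can carry comparable
Gaussian mass in our construction only if they are within distance $O(1)$. The
regions must also be nearly disjoint, so few of them can lie near any given
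one. An expander has no embedding with both properties.

We use instead the mod-$2$ homology cover of an expander. Arzhantseva, Guentner
and \v{S}pakula~\cite{AGS12} used such covers to obtain bounded-degree graphs
that embed coarsely in Hilbert space although they lack Property~A. The cover
is a subgraph of the hypercube $\{0,1\}^a$ in which balls of radius $r$ have
only $2^{O(r)}$ points. A halving argument shows that all of its subgraphs with
at most $2^{\Omega(a)}$ vertices are sparse. Planted and random
Tanner-type constraints~\cite{Tan81} therefore agree on every set of that size.

\paragraph{A Matching Upper Bound.}
As in the algorithm of~\cite{NP24}, we apply noise, pass to low degree, and
apply a nonlinearity last. Adding noise of magnitude $\sigma$ changes $\ind_K$
by $O(\sigma n^{1/4})$, which is the source of the exponent $\sqrt n/\eps^2$.
Thresholding the smoothed function at $1/2$ cancels this first-order error, as
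in the diffusion scheme of Merriman, Bence and Osher~\cite{MBO92}. Using
Ehrhard's inequality, we show that the remaining error is about
$\sigma^2\sqrt n$. So every convex set is close to a polynomial threshold
function of degree $\widetilde O(\sqrt n/\eps)$.

\subsection{Discussion}

Some questions remain.
\begin{itemize}
\item Our thresholds $\eps_1,\eps_2$ are close to $1/2$, and our constants are
very poor. What is the complexity when $\eps_2/\eps_1$ is a large constant?
\item Can the logarithmic factors in Theorem~\ref{thm:upper} be removed?
\item Can Theorem~\ref{thm:upper} be achieved in time polynomial in the number
of samples?
\end{itemize}

\section{Preliminaries}

Constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. We write $|x|$
for the Euclidean norm of a vector or the size of a set, and $a=b\pm\delta$ for
$|a-b|\le\delta$. The boundary of a convex set has measure zero, so we may
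assume that all convex sets are Borel.

\subsection{Gaussian Space}

Let $\varphi$ be the standard Gaussian density in the relevant dimension, and
let $\Phi$ be the one-dimensional distribution function. For $\rho\in(0,1)$ and
$\sigma=\sqrt{1-\rho^2}$, the noise operator is
$T_\rho g(x):=\E_{Z\sim\gamma}[g(\rho x+\sigma Z)]$. It preserves means and
multiplies the degree-$j$ Hermite component by $\rho^j$. For a polytope $K$,
let $\surf(K):=\int_{\partial K}\varphi$.

\begin{fact}\label{fact:gauss}
Let $A,A'$ be nonempty convex sets, let $s\in[0,1]$, and let $K$ be a bounded
convex polytope.
\begin{enumerate}
\item[(i)] $\gamma((1-s)A+sA')\ge\gamma(A)^{1-s}\gamma(A')^s$.
\item[(ii)] (Ehrhard~\cite{Ehr83})
$\Phi^{-1}(\gamma((1-s)A+sA'))\ge(1-s)\Phi^{-1}(\gamma(A))+s\,\Phi^{-1}(\gamma(A'))$
if $0<\gamma(A),\gamma(A')<1$.
\item[(iii)] (Ledoux~\cite{Led94})
$\E_\gamma[\ind_K(1-T_\rho\ind_K)]\le\frac{\arccos\rho}{\sqrt{2\pi}}\surf(K)\le\sigma\,\surf(K)$.
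\end{enumerate}
\end{fact}

We also need a version of Ball's surface area bound that is sensitive to
volume. The proof, in Appendix~\ref{app}, follows Nazarov~\cite{Naz03}.

\begin{lemma}\label{lem:surf}
Let $K\subseteq\R^n$ be a bounded convex polytope with $\gamma(K)=\mu>0$, and
let $L=\ln(e/\mu)$. Then $\surf(K)^2=O(L+\mu\sqrt{nL})$.
\end{lemma}

\subsection{Spherical Caps}

If $\xi\in\R^d$ is rotation invariant and $|\xi|^2\le d$ always, then the usual
bound on caps~\cite[Lemma 2.2]{Bal97} gives
\begin{equation}\label{eq:tail}
\Pr[\ip{p}{\xi}\ge s]\le e^{-s^2/(2|p|^2)}\qquad\text{for all }p\neq0,\ s>0.
\end{equation}
The following sharper estimate is also proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:cap}
If $y$ is uniform on the unit sphere of $\R^{d+1}$, with $d\ge2$, and $0<s<1$,
then $\Pr[y_1\ge s]\le(1-s^2)^{d/2}/(s\sqrt d)$.
\end{lemma}

\subsection{Ramanujan Graphs}

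Throughout, $\Delta:=402$ and $q:=409$. The next fact is the construction of
Lubotzky, Phillips and Sarnak~\cite{LPS88} for the prime $401$, together with
the density of primes congruent to $1$ modulo $4$.

\begin{fact}\label{fact:lps}
For every large enough $m^*$ there is a simple connected $\Delta$-regular graph
$G_0=(V_0,E_0)$ on $m\in[m^*/20,m^*]$ vertices whose second largest adjacency
eigenvalue is at most $41$ and whose girth is at least $\frac12\log_\Delta m$.
\end{fact}

By the eigenvalue bound, a set $S\subseteq V_0$ induces average degree at most
$\Delta|S|/m+41$. Hence
\begin{equation}\label{eq:mix}
\text{every nonempty subgraph of $G_0$ of minimum degree $\ge100$ has at least $m/7$ vertices.}
\end{equation}

\section{Local Estimators}\label{sec:local}

Let $V$ be a subset of a hypercube. A \emph{statistic} assigns a real number to
each labeling $\Psi=(\Psi_v)_{v\in V}$. The local estimators of~\cite{NP24}
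read $\Psi$ on a Hamming ball around a random point. Since we want to handle
adaptive testers, we let the estimator choose the shape of its neighborhood.

\begin{definition}
A \emph{$Q$-local estimator} is a randomized procedure that reads $\Psi_v$ at
no more than $Q$ adaptively chosen points $v$ and outputs a number in $[0,1]$.
\end{definition}

\subsection{The Action Graph}

Let $G_0$ be as in Fact~\ref{fact:lps}, and fix $s_0\in V_0$. We identify
subsets of $E_0$ with points of $\{0,1\}^{E_0}$. Let $V$ be the collection of
edge sets $v\subseteq E_0$ whose set of odd-degree vertices equals
$\{s_0\}\triangle\{s\}$ for some $s\in V_0$. This $s$ is unique, and we call it
$s(v)$.

The \emph{action graph} $G=(V,E)$ joins $v$ to $v\triangle\{e\}$ for every edge
$e$ of $G_0$ at $s(v)$. We call $e$ the \emph{direction} of this edge. Note
that $s(v\triangle\{e\})$ is the other endpoint of $e$. So the relation is
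symmetric, and $G$ is simple and $\Delta$-regular.

\begin{lemma}\label{lem:growth}
For every $v\in V$ we have $\sum_{v'\in V}\Delta^{-3|v\triangle v'|}\le3$.
\end{lemma}

\begin{proof}
The odd-degree vertices of $v\triangle v'$ are $\{s(v)\}\triangle\{s(v')\}$. So
$v\triangle v'$ is an edge-disjoint union of some cycles and a possibly empty
path starting at $s(v)$. There are at most $\Delta^\ell$ such paths of length
$\ell$, and at most $m\Delta^\ell$ cycles of length $\ell$. Writing $g$ for the
girth, we have $m\Delta^{-2g}\le1$. The sum is therefore at most
\[
\sum_{\ell\ge0}\Delta^{-2\ell}\cdot\prod_{\text{cycles }C}\bigl(1+\Delta^{-3|C|}\bigr)
\le1.01\exp\Bigl(m\sum_{\ell\ge g}\Delta^{-2\ell}\Bigr)\le1.01\,e^{1.01}\le3.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sparse}
If a nonempty set $S\subseteq V$ induces minimum degree at least $101$ in $G$,
then $|S|\ge2^{m/120}$.
\end{lemma}

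\begin{proof}
We maintain a matching $D\subseteq E_0$ and a nonempty set $S'$ consisting of
all points of $S$ with certain prescribed values in the coordinates $D$. The
invariant is $|S'|\le2^{-|D|}|S|$. Initially $D=\emptyset$ and $S'=S$.

Suppose $|D|<m/120$. For $v\in S'$, at most one edge at $s(v)$ lies in $D$. So
$v$ has at least $100$ neighbors in $S'$. It follows that the directions of the
edges inside $S'$ form a subgraph of $G_0$ of minimum degree at least $100$. By
\eqref{eq:mix}, this subgraph has at least $50m/7>7m$ edges. At most
$2\Delta|D|<7m$ edges of $G_0$ share an endpoint with an edge of $D$. Hence
some edge inside $S'$ has a direction $e$ for which $D\cup\{e\}$ is a larger
matching.

Coordinate $e$ takes both values on $S'$. Add $e$ to $D$, and replace $S'$ by
the smaller of the two parts. This preserves the invariant. When the process
stops we have $|D|\ge m/120$ and $|S'|\ge1$.
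\end{proof}

\subsection{The $\Dyes$ and $\Dno$ Distributions}

Let $\RS\subseteq\F_q^\Delta$ be the Reed--Solomon code of dimension $100$.
Every assignment to at most $100$ coordinates extends to a codeword. Number the
edges at each $v\in V$ arbitrarily, so that a map $g:E\to\F_q$ restricts to a
vector $g|_v\in\F_q^\Delta$.

An \emph{instance} $\Psi$ labels each $v\in V$ by a coset $\Psi_v$ of $\RS$.
Our statistic is
\[
\val(\Psi):=\max_{g:E\to\F_q}\ \frac{|\{v\in V:\ g|_v\in\Psi_v\}|}{|V|}.
\]
To draw from $\Dyes$, choose $g$ uniformly and set $\Psi_v=g|_v+\RS$. To draw
from $\Dno$, choose the cosets independently and uniformly.

\begin{proposition}\label{prop:gap}
Under $\Dyes$ we always have $\val(\Psi)=1$. Under $\Dno$ we have
$\val(\Psi)\le0.9$ except with probability $2^{-|V|}$.
\end{proposition}

\begin{proof}
The first claim is immediate. Under $\Dno$, a fixed $g$ satisfies each vertex
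independently with probability $q^{-302}$. A union bound over $g$ and over the
satisfied set bounds the failure probability by
$q^{201|V|}\cdot2^{|V|}\cdot q^{-302\cdot0.9|V|}\le2^{-|V|}$.
\end{proof}

\begin{proposition}\label{prop:indist}
If $Q<2^{m/120}$, then every $Q$-local estimator has the same output
distribution under $\Dyes$ and under $\Dno$.
\end{proposition}

\begin{proof}
Fix $S\subseteq V$ with $|S|\le Q$. By Lemma~\ref{lem:sparse}, every nonempty
subset of $S$ has a vertex with at most $100$ neighbors in that subset. So $S$
can be ordered in such a way that each vertex has at most $100$ earlier
neighbors.

Draw $\Psi$ from $\Dyes$ and consider $v\in S$. Condition on the values of $g$
on all edges that touch earlier vertices. This determines all earlier cosets.
It fixes at most $100$ coordinates of $g|_v$ and leaves the others uniform.
Every vector agrees with a codeword on the fixed coordinates, so the vectors
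that vanish there map onto $\F_q^\Delta/\RS$. Hence $\Psi_v$ is conditionally
uniform, and $(\Psi_v)_{v\in S}$ has the same law as under $\Dno$.

Now fix the estimator's randomness, making it a decision tree. Reaching a given
leaf is an event about one fixed set of at most $Q$ cosets. It therefore has
the same probability under both distributions.
\end{proof}

By Lemma~\ref{lem:growth}, a Hamming ball of radius $r$ around a point of $V$
contains at most $3\Delta^{3r}$ points of $V$. So estimating $\val$ needs radius
linear in the dimension $|E_0|=201m$, in contrast with the mean.

\section{Warmup: Convex Sets Compute $\val$}\label{sec:warmup}

We first ignore the Gaussian measure and show how a convex set can be made to
solve the optimization problem defining $\val(\Psi)$.

\paragraph{Conflicts.}
We use the conflict graph of~\cite{FGLSS96}. The set of \emph{nodes} is
$U:=V\times\F_q^\Delta$. Two distinct nodes $(v,b)$ and $(v',b')$
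\emph{conflict} if $v=v'$, or if $vv'\in E$ and $b,b'$ give this edge different
values. An \emph{atom} is a set consisting of one node or of two conflicting
nodes. Let $\calA$ be the set of atoms, with weights
\[
\omega_{\{(v,b)\}}:=\ind[b\in\Psi_v],\qquad\omega_{\{u,u'\}}:=-1.
\]
Since $G$ is regular, there are absolute constants $A_0$ and $\mu_0$, with
$-A_0\le\mu_0<0$, such that $|\calA|=A_0|V|$ and
$\sum_\alpha\omega_\alpha=\mu_0|V|$ for every $\Psi$. Moreover,
\begin{equation}\label{eq:fglss}
\max_{I\subseteq U}\ \sum_{\alpha\in\calA:\ \alpha\subseteq I}\omega_\alpha=|V|\val(\Psi),
\quad\text{and a conflict-free $I$ attains the maximum.}
\end{equation}
Indeed, deleting a node that conflicts with another node of $I$ never decreases
the sum. The conflict-free sets are exactly the subsets of
$\{(v,g|_v):v\in V\}$ for some $g$.

\paragraph{The Embedding.}
For $u=(v,b)$, let $\pi_u\in\R^{E_0}\times\R^{V_0\times\F_q^\Delta}$ have first
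part $v-\frac12\ind$, and let its second part be the standard basis vector
indexed by $(s(v),b)$. All of these vectors have squared norm $201m/4+1$. We
claim that
\begin{equation}\label{eq:embed}
\begin{gathered}
|\pi_u-\pi_{u'}|^2\ge2\ \text{ if }u\ne u',\qquad
|\pi_u-\pi_{u'}|^2\le3\ \text{ if $u,u'$ conflict},\\
\sum_{u'\in U}\Delta^{-3|\pi_u-\pi_{u'}|^2}\le3q^\Delta.
\end{gathered}
\end{equation}
For the first bound, either the basis vectors differ, or $v\triangle v'$ is
nonempty with all degrees even and so has at least three edges. The second
bound holds because $|v\triangle v'|\le1$. The third follows from
Lemma~\ref{lem:growth}.

\paragraph{Points and Halfspaces.}
Let $R\ge4$ be a constant. Pad the vectors with zeros so that they lie in
$\R^d$, and set
\[
p_u:=R\pi_u,\qquad t:=|p_u|,\qquad p_\alpha:=\frac1{|\alpha|}\sum_{u\in\alpha}p_u.
\]
Let $\xi\in\R^d$ be rotation invariant with $|\xi|^2\le d$, and let $\zeta$ be
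independent and uniform on $[0,1]$. Using the same $\xi$ and $\zeta$ for all
atoms, define points and halfspaces in $\R\times\R^d$ by
\begin{align*}
X_\alpha&:=(z_\alpha,\ p_\alpha+\xi),\qquad\text{where }
z_\alpha:=t+\frac{\zeta-\ip{p_\alpha}{\xi}}{t},\\
H_u&:=\Bigl\{(z,y):\ tz+\ip{p_u}{y}\ge2t^2-\tfrac78R^2\Bigr\}.
\end{align*}
The first coordinate is chosen to cancel the large term $\ip{p_\alpha}{\xi}$,
both in the test for membership in $H_u$ and in $|X_\alpha|^2$.

\begin{lemma}\label{lem:sound}
For every convex $K\subseteq\R^{d+1}$ and every outcome of $\xi,\zeta$,
\[
\sum_{\alpha\in\calA}\omega_\alpha\ind[X_\alpha\in K]\le|V|\val(\Psi).
\]
\end{lemma}

\begin{proof}
Let $I=\{u:X_{\{u\}}\in K\}$. The point $X_\alpha$ is an affine function of
$p_\alpha$, so $X_{\{u,u'\}}$ is the midpoint of $X_{\{u\}}$ and $X_{\{u'\}}$.
Hence $K$ contains $X_\alpha$ for every conflict $\alpha\subseteq I$. Conflicts
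have negative weight, so the sum is at most
$\sum_{\alpha\subseteq I}\omega_\alpha$. Now apply \eqref{eq:fglss}.
\end{proof}

For the converse, we show that each halfspace cuts off precisely the atoms
that contain its node.

\begin{lemma}\label{lem:pattern}
For every $\eta>0$ there is an $R\ge4$, depending only on $\eta$, such that for
every atom $\alpha$, with probability at least $1-\eta$,
\[
|z_\alpha-t|\le R\qquad\text{and}\qquad\{u\in U:X_\alpha\in H_u\}=\alpha.
\]
\end{lemma}

\begin{proof}
Since $|p_\alpha|\le t$ and $t\ge1$, \eqref{eq:tail} shows that the first
condition fails with probability at most $2e^{-(R-1)^2/2}$.

For a node $u$, let $\delta_u$ be the average of $|p_u-p_{u'}|^2$ over
$u'\in\alpha$. Then $\ip{p_u}{p_\alpha}=t^2-\delta_u/2$ and
$|p_u-p_\alpha|^2\le\delta_u$. Substituting into the definition of $H_u$, we
see that $X_\alpha\in H_u$ if and only if
\[
\zeta+\ip{p_u-p_\alpha}{\xi}\ \ge\ \frac{\delta_u}2-\frac78R^2.
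\]

If $u\in\alpha$, then $\delta_u\le\frac32R^2$ by \eqref{eq:embed}. The
inequality can then fail only if $\ip{p_u-p_\alpha}{\xi}<-R^2/8$. By
\eqref{eq:tail}, this has probability at most $e^{-R^2/192}$.

If $u\notin\alpha$, then $\delta_u\ge2R^2\ge32$. The inequality then requires
$\ip{p_u-p_\alpha}{\xi}\ge\delta_u/2-7\delta_u/16-1\ge\delta_u/32$, which has
probability at most $e^{-\delta_u/2048}$. Fix $u_0\in\alpha$, so that
$\delta_u\ge R^2|\pi_u-\pi_{u_0}|^2/2$. Put $\lambda=e^{-R^2/4096}$, and take
$R$ large enough that $\lambda\le\Delta^{-3}$. By \eqref{eq:embed}, the total
over $u\notin\alpha$ is at most
\[
\sum_{u\ne u_0}\lambda^{|\pi_u-\pi_{u_0}|^2}\le(\lambda\Delta^3)^2\cdot3q^\Delta.
\]
All of these bounds are independent of $m$ and $d$, and tend to zero as
$R\to\infty$.
\end{proof}

\section{Lower Bound}\label{sec:lower}

We now show that a tolerant convexity tester yields a local estimator for
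$\val$.

\begin{theorem}\label{thm:transfer}
There is a constant $c>0$ such that the following holds. Let $0<\kappa\le c$,
put $c_\kappa:=(1+\kappa\mu_0)/2$, and suppose that
$1/c\le m\le c\min\{\sqrt n/\kappa,\ n\}$. Then every instance $\Psi$ on $G$
can be assigned a function $f_\Psi:\R^n\to\{0,1\}$ so that:
\begin{enumerate}
\item[(a)] For each $x$, the value $f_\Psi(x)$ depends on at most one coset
$\Psi_v$, where $v$ is determined by $x$.
\item[(b)] $\dist(f_\Psi,\Conv)\ge c_\kappa-\kappa\val(\Psi)-\kappa/100$.
\item[(c)] Some intersection $K$ of at most $2^{m/c}$ halfspaces has
$\dist(f_\Psi,K)\le c_\kappa-\kappa\val(\Psi)+\kappa/100$.
\end{enumerate}
\end{theorem}

Fix $\eta:=1/(400A_0)$ and the corresponding $R$ from
Lemma~\ref{lem:pattern}, and let $d:=n-2$. The constant $c$ is chosen last, and
no hidden constant below depends on it. Since $t^2=\Theta(m)$, for small $c$
the embedding fits in $\R^d$, and we have $d\ge16$ and $3R^2\le t^2\le d/8$.
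Set
\[
\theta:=1-\frac{2t^2}d\ge\frac34,\qquad W:=\min\Bigl\{\sqrt d,\ \frac d{t^2}\Bigr\}.
\]
We let $\xi$ have a uniformly random direction, with $|\xi|^2$ independent of
it and uniform on $[\theta d-W,\ \theta d]$.

\subsection{Filling Gaussian Space}

The points $X_\alpha$ are concentrated on a set of very small Gaussian measure.
As in Nazarov's construction~\cite{Naz03}, we take as many randomly rotated
copies as fit. The next two lemmas bound the density of one point and the
measure of one halfspace. Their exponential factors cancel exactly.

\begin{lemma}\label{lem:density}
Let $\varrho_\alpha$ be the density of $X_\alpha$ with respect to $\gamma$ on
$\R^{d+1}$. There is a number $B=O(t\,\theta^{-d/2}\sqrt d/W)$ such that
whenever $|z_\alpha-t|\le R$,
\[
|X_\alpha|^2\le d+2+R^2\qquad\text{and}\qquad\varrho_\alpha(X_\alpha)\le B.
\]
\end{lemma}

\begin{proof}
Expanding $z_\alpha^2=t^2+2t(z_\alpha-t)+(z_\alpha-t)^2$ gives
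\begin{equation}\label{eq:norm}
|X_\alpha|^2=|\xi|^2+t^2+|p_\alpha|^2+2\zeta+(z_\alpha-t)^2\le|\xi|^2+2t^2+2+R^2.
\end{equation}
This proves the first claim.

Let $\chi$ be the chi-squared density with $d$ degrees of freedom. The density
of $\xi$ with respect to $\gamma$ is $1/(W\chi(|\xi|^2))$ on its support. The
map $(\zeta,\xi)\mapsto X_\alpha$ is an affine bijection with Jacobian $1/t$.
So by \eqref{eq:norm},
\[
\varrho_\alpha(X_\alpha)=\frac{\sqrt{2\pi}\;t\;e^{(|X_\alpha|^2-|\xi|^2)/2}}{W\chi(|\xi|^2)}
=O\Bigl(\frac{t\,e^{t^2}}{W\chi(|\xi|^2)}\Bigr).
\]
For $s\le d$ we have $\chi(s)\ge\chi(d)e^{h(s)}$, where
$h(s)=\frac d2\ln\frac sd+\frac{d-s}2$. Stirling's formula gives
$\chi(d)=\Omega(1/\sqrt d)$. On $[\theta d-W,\theta d]$ we have $s\ge d/2$, so
$h'(s)=\frac{d-s}{2s}\le\frac{2t^2+W}d$. By the choice of $W$, it follows that
$h(s)\ge h(\theta d)-3$ on this interval. Since
$e^{h(\theta d)}=\theta^{d/2}e^{t^2}$, we get
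$\chi(|\xi|^2)=\Omega(\theta^{d/2}e^{t^2}/\sqrt d)$, which proves the second
claim.
\end{proof}

\begin{lemma}\label{lem:foreign}
Let $x\in\R^{d+1}$ satisfy $|x|^2\le d+2+R^2$, and let $O$ be a Haar-random
orthogonal matrix. Then for every node $u$,
\[
\Pr[x\in OH_u]\le\beta:=e^{2R^2}\theta^{d/2}/t.
\]
\end{lemma}

\begin{proof}
The normal vector $(t,p_u)$ has squared length $2t^2$. So $H_u$ does not
contain the origin, and its squared distance from the origin is at least
$2t^2-\frac74R^2$. Using $2t^2/d\le1/4$,
\[
\frac{2t^2-\frac74R^2}{d+2+R^2}\ \ge\ \frac{2t^2-\frac74R^2-\frac14(2+R^2)}{d}\ \ge\ \frac{2t^2-3R^2}d=:s^2.
\]
By Lemma~\ref{lem:cap}, the probability is at most $(1-s^2)^{d/2}/(s\sqrt d)$.
Finally, $s\sqrt d\ge t$ and
$(1-s^2)^{d/2}=(\theta+3R^2/d)^{d/2}\le\theta^{d/2}e^{2R^2}$.
\end{proof}

We use $M:=\lfloor\eta/(|U|\beta)\rfloor$ copies. Note that
$|U|\le q^\Delta2^{201m}$, $\beta\le e^{2R^2-t^2}$ and $t^2\ge804m$. So
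$M\ge1$ when $m\ge1/c$, and therefore $M\ge\eta/(2|U|\beta)$.

Given orthogonal matrices $O_1,\dots,O_M$, let $\Omega_{i,\alpha}$ be the set
of $x\in\R^{d+1}$ such that
\[
\varrho_\alpha(O_i^{-1}x)\le B\qquad\text{and}\qquad
\{(j,u):x\in O_jH_u\}=\{i\}\times\alpha.
\]
The second condition makes these sets pairwise disjoint.

Choose the matrices independently at random, and fix $i$ and $\alpha$. With
probability at least $1-\eta$, the event of Lemma~\ref{lem:pattern} holds, and
then Lemma~\ref{lem:density} applies. Given this event,
Lemma~\ref{lem:foreign} shows that $O_iX_\alpha$ lies in some $O_jH_u$ with
$j\ne i$ with probability at most $M|U|\beta\le\eta$. Thus
$\Pr[O_iX_\alpha\notin\Omega_{i,\alpha}]\le2\eta$. By averaging, we can fix
matrices for which
\begin{equation}\label{eq:loss}
\frac1{M|V|}\sum_{i,\alpha}\Pr_{\xi,\zeta}[O_iX_\alpha\notin\Omega_{i,\alpha}]\le2\eta A_0=\frac1{200}.
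\end{equation}
None of these choices depends on $\Psi$.

\subsection{The Hard Functions}

Define $F_\Psi:\R^{d+1}\to\R$ by
\[
F_\Psi(x):=\frac{\kappa}{M|V|}\sum_{i,\alpha}\omega_\alpha\,\varrho_\alpha(O_i^{-1}x)\,\ind[x\in\Omega_{i,\alpha}].
\]
At most one term is nonzero at any $x$. Hence, for small $c$,
\[
|F_\Psi(x)|\le\frac{\kappa B}{M|V|}\le\frac{2\kappa q^\Delta\beta B}{\eta}
=O\Bigl(\kappa\max\Bigl\{1,\frac{t^2}{\sqrt d}\Bigr\}\Bigr)=O(c)\le1.
\]

\begin{lemma}\label{lem:soft}
We have $\E_\gamma[F_\Psi]=\kappa(\mu_0\pm\frac1{200})$. Every convex
$K\subseteq\R^{d+1}$ satisfies
$\E_\gamma[F_\Psi\ind_K]\le\kappa(\val(\Psi)+\frac1{200})$. Some intersection
$K$ of at most $2^{m/c}$ halfspaces satisfies
$\E_\gamma[F_\Psi\ind_K]\ge\kappa(\val(\Psi)-\frac1{200})$.
\end{lemma}

\begin{proof}
For every Borel set $K$,
\begin{equation}\label{eq:corr}
\E_\gamma[F_\Psi\ind_K]=\frac\kappa{M|V|}\sum_{i,\alpha}\omega_\alpha\Pr[O_iX_\alpha\in K\cap\Omega_{i,\alpha}].
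\end{equation}
By \eqref{eq:loss}, dropping the sets $\Omega_{i,\alpha}$ changes the right
side by at most $\kappa/200$. Taking $K=\R^{d+1}$ gives the first claim.
Applying Lemma~\ref{lem:sound} to each $O_i^{-1}K$ gives the second.

For the third claim, let $I$ be a conflict-free maximizer in \eqref{eq:fglss}.
Let $K$ be the intersection of the complements of $O_iH_u$, over all $i$ and
all $u\notin I$. Then $\Omega_{i,\alpha}$ is contained in $K$ if
$\alpha\subseteq I$, and is disjoint from $K$ otherwise. The claim follows from
\eqref{eq:corr} and \eqref{eq:loss}. The number of halfspaces is at most
$M|U|\le1/\beta\le t\,\theta^{-d/2}\le e^{2t^2}\le2^{m/c}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
We use the remaining coordinate to make $F_\Psi$ Boolean. Let $J:=2400/\kappa$,
and for $(x,s)\in\R^{d+1}\times\R$ set
\[
f_\Psi(x,s):=\ind\Bigl[\,Js-\lfloor Js\rfloor<\frac{1+F_\Psi(x)}2\Bigr].
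\]
Part (a) holds because $x$ lies in at most one $\Omega_{i,\alpha}$, and
$\omega_\alpha$ depends on at most one coset.

Fix $x$. The function $s\mapsto f_\Psi(x,s)-(1+F_\Psi(x))/2$ has period $1/J$
and mean zero, so it has an antiderivative bounded by $1/J$. Integrating by
parts, its integral against $\varphi$ over any interval is at most
$4\varphi(0)/J\le2/J$ in absolute value. A convex set $K\subseteq\R^n$ meets
each line in an interval. Therefore
\[
\dist(f_\Psi,K)=\E[f_\Psi]+\E[(1-2f_\Psi)\ind_K]
=\frac{1+\E[F_\Psi]}2-\E[F_\Psi(x)\ind_K(x,s)]\pm\frac6J.
\]
For (b), apply Lemma~\ref{lem:soft} to each slice $\{x:(x,s)\in K\}$, which is
convex. For (c), take the cylinder over the set given by that lemma. In both
cases the total error is at most $\kappa/400+\kappa/200+6/J=\kappa/100$.
\end{proof}

\subsection{Putting It All Together}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\kappa=12.5\,\eps$, $\eps_1=c_\kappa-0.99\kappa$ and
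$\eps_2=c_\kappa-0.91\kappa$. Then $\eps_2-\eps_1=\eps$. Since
$-A_0\le\mu_0<0$, both thresholds lie in $(0,1/2)$ when $c_0$ is small. Choose
$G_0$ by Fact~\ref{fact:lps} with $m^*=c\min\{\sqrt n/\kappa,n\}$. When $c_0$
is small, the hypotheses of Theorem~\ref{thm:transfer} hold.

By Proposition~\ref{prop:gap} and Theorem~\ref{thm:transfer}, $f_\Psi$ is
always $\eps_1$-close to convex under $\Dyes$. Under $\Dno$ it is $\eps_2$-far
from convex except with probability $2^{-|V|}$. So a tolerant tester accepts
$f_\Psi$ with probability at least $2/3$ in the first case, and with
probability at most $1/3+2^{-|V|}<2/3$ in the second.

By part (a), running a $Q$-query tester on $f_\Psi$ is a $Q$-local estimator
for $\Psi$. Proposition~\ref{prop:indist} now gives $Q\ge2^{m/120}$.
\end{proof}

For intersections of $k$ halfspaces, fix $\eps=c_0$ and take $m^*=c\log_2k$,
with $k$ large and $n\ge\log_2^2k$. By part (c), the same argument gives
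$Q\ge k^{\Omega(1)}$.

\section{Upper Bound}\label{sec:upper}

Theorem~\ref{thm:upper} follows from a structural statement.

\begin{proposition}\label{prop:ptf}
Let $0<\eps\le1/4$. For every convex $K\subseteq\R^n$ there is a polynomial $p$
of degree $O((\sqrt n/\eps+1/\eps^2)\log^2(1/\eps))$ such that
$\gamma(K\triangle\{p>0\})=O(\eps)$.
\end{proposition}

The main step is to show that thresholding slightly above $1/2$ loses volume
only to second order.

\begin{lemma}\label{lem:second}
Let $K$ be a bounded convex polytope with $\gamma(K)=\mu>0$. Let
$P=T_\rho\ind_K$ and $\nu=\E_\gamma[\ind_K(1-P)]$. Then for $0<\eps\le1/4$,
\[
\gamma(\{P\ge\Phi(\eps)\})\ge\mu-\eps-O(\nu^2/\mu).
\]
\end{lemma}

\begin{proof}
If $\nu\ge\mu/100$, then $\mu=O(\nu^2/\mu)$ and there is nothing to prove. So
assume that $\nu<\mu/100$.

We have $P(x)=\gamma((K-\rho x)/\sigma)$. By Fact~\ref{fact:gauss}(ii), the
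function $\Phi^{-1}\circ P$ is concave. By Fact~\ref{fact:gauss}(i), the
nondecreasing function
\[
\Lambda(a):=\gamma(\{\Phi^{-1}\circ P\ge-a\})
\]
is therefore log-concave. If $Z$ is a standard normal variable, then $\Phi(-Z)$
is uniform on $[0,1]$. Hence $\E[\Lambda(Z)]=\E_\gamma[P]=\mu$.

Since $\E_\gamma[P]=\mu$, we also have $\E_\gamma[(1-\ind_K)P]=\nu$. Markov's
inequality gives
\[
\Lambda(0)\le\mu+2\nu\qquad\text{and}\qquad
\Lambda(-2)\ge\mu-\nu/\Phi(-2)\ge\mu-44\nu\ge\mu/2.
\]
Let $\lambda\ge0$ be a supergradient of $\ln\Lambda$ at $-\eps$. By concavity,
$\lambda\le\ln(\Lambda(0)/\Lambda(-2))\le92\nu/\mu\le1$. Also
$\Lambda(a)\le\Lambda(-\eps)e^{\lambda(a+\eps)}$ for all $a$. Taking the
expectation over $a=Z$ gives $\mu\le\Lambda(-\eps)e^{\lambda\eps+\lambda^2/2}$.
So $\Lambda(-\eps)\ge\mu(1-\lambda\eps-\lambda^2/2)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ptf}]
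Every convex set is arbitrarily close in measure to a bounded polytope, so
assume that $K$ is one. Assume also that $\gamma(K)\ge2\eps$, since otherwise
$p=-1$ works. Set
\[
\sigma^2:=\frac{\eps}{(\sqrt n+1/\eps)\ln(1/\eps)},\qquad
\rho:=\sqrt{1-\sigma^2},\qquad K':=\rho K,\qquad P:=T_\rho\ind_{K'}.
\]
The relative entropy of $N(0,\rho^2I)$ with respect to $\gamma$ is
$\frac n2(-\sigma^2-\ln(1-\sigma^2))\le n\sigma^4/2$. By Pinsker's inequality,
$\mu:=\gamma(K')$ satisfies $\mu\ge\gamma(K)-\sigma^2\sqrt n/2\ge\gamma(K)-\eps\ge\eps$.

If $x\notin K$, then $K'$ lies on one side of a hyperplane through $\rho x$. So
$P\le1/2$ outside $K$. Next, let $\nu=\E_\gamma[\ind_{K'}(1-P)]$. By
Fact~\ref{fact:gauss}(iii) and Lemma~\ref{lem:surf},
\[
\frac{\nu^2}\mu\le\frac{\sigma^2\,\surf(K')^2}{\mu}
=O\bigl(\sigma^2(1/\eps+\sqrt n)\ln(1/\eps)\bigr)=O(\eps).
\]
Apply Lemma~\ref{lem:second} to $K'$. It shows that the set
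$\{P\ge\Phi(\eps)\}$, which is contained in $K$, has measure at least
$\gamma(K)-O(\eps)$. On this set $P\ge1/2+\eps/3$.

Let $P_D$ be the Hermite truncation of $P$ at degree
$D=\lceil4\ln(1/\eps)/\sigma^2\rceil$. Then
$\|P-P_D\|_2\le\rho^D\le\eps^2$. So $|P-P_D|<\eps/6$ outside a set of measure
$36\eps^2$. The polynomial $p=P_D-1/2-\eps/6$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Apply Proposition~\ref{prop:ptf} with $\eps$ divided by a large constant. Since
$\eps\ge1/\sqrt n$, every convex set is within $\eps/2$ of a polynomial
threshold function of degree $D=O(\sqrt n\log^2(1/\eps)/\eps)$. Let
$\mathcal P$ be the class of all such functions that are within $\eps/2$ of
some convex set. Then $\dist(f,\mathcal P)=\dist(f,\Conv)\pm\eps/2$.

The class $\mathcal P$ has VC dimension at most $\binom{n+D}D\le(n+1)^D$. By
uniform convergence, with probability $2/3$ a sample of size
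$O((n+1)^D/\eps^2)$ estimates $\dist(f,g)$ to within $\eps/2$ for all
$g\in\mathcal P$ at once. Output the least empirical error.
\end{proof}

\begin{thebibliography}{CDNSW25}\small
\bibitem[AGS12]{AGS12} G.~Arzhantseva, E.~Guentner, and J.~\v{S}pakula. Coarse non-amenability and coarse embeddings. \emph{Geom. Funct. Anal.}, 2012.
\bibitem[Bal93]{Bal93} K.~Ball. The reverse isoperimetric problem for Gaussian measure. \emph{Discrete Comput. Geom.}, 1993.
\bibitem[Bal97]{Bal97} K.~Ball. An elementary introduction to modern convex geometry. In \emph{Flavors of Geometry}, 1997.
\bibitem[BOT02]{BOT02} A.~Bogdanov, K.~Obata, and L.~Trevisan. A lower bound for testing 3-colorability in bounded-degree graphs. FOCS 2002.
\bibitem[CDLNS24]{CDLNS24} X.~Chen, A.~De, Y.~Li, S.~Nadimpalli, and R.~Servedio. Mildly exponential lower bounds on tolerant testers for monotonicity, unateness, and juntas. SODA 2024.
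\bibitem[CDNSW25]{CDNSW25} X.~Chen, A.~De, S.~Nadimpalli, R.~Servedio, and E.~Waingarten. Lower bounds for convexity testing. SODA 2025.
\bibitem[CFSS17]{CFSS17} X.~Chen, A.~Freilich, R.~Servedio, and T.~Sun. Sample-based high-dimensional convexity testing. RANDOM 2017.
\bibitem[DMN21]{DMN21} A.~De, E.~Mossel, and J.~Neeman. Robust testing of low dimensional functions. STOC 2021.
\bibitem[Ehr83]{Ehr83} A.~Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.}, 1983.
\bibitem[FGLSS96]{FGLSS96} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{J. ACM}, 1996.
\bibitem[KOS08]{KOS08} A.~Klivans, R.~O'Donnell, and R.~Servedio. Learning geometric concepts via Gaussian surface area. FOCS 2008.
\bibitem[Led94]{Led94} M.~Ledoux. Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space. \emph{Bull. Sci. Math.}, 1994.
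\bibitem[LPS88]{LPS88} A.~Lubotzky, R.~Phillips, and P.~Sarnak. Ramanujan graphs. \emph{Combinatorica}, 1988.
\bibitem[MBO92]{MBO92} B.~Merriman, J.~Bence, and S.~Osher. Diffusion generated motion by mean curvature. UCLA CAM Report, 1992.
\bibitem[Naz03]{Naz03} F.~Nazarov. On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure. In \emph{Geometric Aspects of Functional Analysis}, 2003.
\bibitem[NP24]{NP24} S.~Nadimpalli and S.~Patel. Optimal non-adaptive tolerant junta testing via local estimators. STOC 2024.
\bibitem[PRR06]{PRR06} M.~Parnas, D.~Ron, and R.~Rubinfeld. Tolerant property testing and distance approximation. \emph{J. Comput. Syst. Sci.}, 2006.
\bibitem[PRW22]{PRW22} R.~Pallavoor, S.~Raskhodnikova, and E.~Waingarten. Approximating the distance to monotonicity of Boolean functions. \emph{Random Struct. Algorithms}, 2022.
\bibitem[PSW26]{PSW26} L.~Pesenti, L.~Slot, and M.~Wiedmer. Agnostic learning in (almost) optimal time via Gaussian surface area. arXiv:2603.06027, 2026.
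\bibitem[Tan81]{Tan81} R.~M.~Tanner. A recursive approach to low complexity codes. \emph{IEEE Trans. Inf. Theory}, 1981.
\end{thebibliography}

\appendix
\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:surf}]
Let $x_0$ be the point of $K$ nearest to the origin. If $x_0\neq0$, then $K$
lies in a halfspace at distance $|x_0|$ from the origin. So in all cases
$\mu\le e^{-|x_0|^2/2}$, and hence $|x_0|\le\sqrt{2L}$. For $x$ on a facet with
outer unit normal $\mathbf n$, put
\[
b(x):=1+|x_0|+\ip{x-x_0}{\mathbf n}.
\]
By convexity $\ip{x-x_0}{\mathbf n}\ge0$, so $b\ge\max\{1,\ip x{\mathbf n}\}$.

The outward prisms over the facets have disjoint interiors, so their total
measure is at most $1$. Therefore
\[
1\ge\int_{\partial K}\varphi(x)\int_0^{1/b(x)}e^{-r\ip x{\mathbf n}-r^2/2}\,dr
\ge e^{-3/2}\int_{\partial K}\frac\varphi b.
\]
The divergence theorem gives
\[
\int_{\partial K}\ip{x-x_0}{\mathbf n}\varphi=\mu\,\E\bigl[\,n-|x|^2+\ip x{x_0}\ \big|\ x\in K\bigr].
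\]
If a random variable $Y$ satisfies $\E e^{\lambda Y}\le e^{a\lambda^2}$ for all
$\lambda>0$, then Jensen's inequality gives
$\lambda\E[Y\mid K]\le a\lambda^2+L$. Optimizing over $\lambda$ gives
$\E[Y\mid K]\le2\sqrt{aL}$. This applies to $Y=n-|x|^2$ with $a=n$, and to
$Y=\ip x{x_0}$ with $a=L$. By Cauchy--Schwarz,
\[
\surf(K)^2\le\int_{\partial K}\frac\varphi b\cdot\int_{\partial K}b\,\varphi
\le e^{3/2}\Bigl((1+\sqrt{2L})\,\surf(K)+2\mu\sqrt{nL}+2\mu L\Bigr).
\]
Solving this quadratic inequality proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cap}]
The density of $y_1$ is $C_d(1-r^2)^{(d-2)/2}$, where
$C_d=\Gamma(\frac{d+1}2)/(\sqrt\pi\,\Gamma(\frac d2))\le\sqrt d$. Hence
\[
\Pr[y_1\ge s]\le\frac{\sqrt d}s\int_s^1r(1-r^2)^{(d-2)/2}\,dr=\frac{(1-s^2)^{d/2}}{s\sqrt d}.\qedhere
\]
\end{proof}

\end{document}
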